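# Nash's continuation problem for compressible fluids with temperature-dependent viscosity and heat conductivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a strong solution of the three-dimensional compressible Navier–Stokes–Fourier system can be continued as long as its density and temperature stay in a compact subset of the state space. The two viscosities and the heat conductivity are arbitrary smooth functions of the temperature, and the equation of state is arbitrary with positive specific heat. The data may be large, and nothing is assumed about the velocity.

## 1. Introduction

Let $\Omega$ be a smooth bounded domain in $\mathbb R^3$, or the torus $\mathbb T^3$. Write $\dot f=\partial_tf+u\cdot\nabla f$, and let $D^\circ u$ be the trace-free symmetric part of $\nabla u$. We study
$$
\dot\rho+\rho\operatorname{div}u=0,\qquad
\rho\dot u=\operatorname{div}(S-p\mathbb I),\qquad
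\rho\dot e=\operatorname{div}(\kappa(\theta)\nabla\theta)+(S-p\mathbb I):\nabla u, \tag{1.1}
$$
where
$$S=S(\theta,\nabla u)=2\mu(\theta)D^\circ u+\eta(\theta)(\operatorname{div}u)\mathbb I .$$
On $\partial\Omega$ we impose $u=0$ and $\partial_{\mathbf n}\theta=0$. Our only constitutive hypothesis is the following.

**(H)** The functions $p(\rho,\theta)$, $e(\rho,\theta)$, $\mu(\theta)$, $\eta(\theta)$, $\kappa(\theta)$ are smooth on a product of open intervals $\mathcal I\times\mathcal J\subset(0,\infty)\times\mathbb R$, and $e_\theta>0$, $\mu>0$, $\kappa>0$, $\eta\ge0$.

Put $U=(u,\theta)$. A *strong solution* on $[0,T)$ is a solution such that $(\rho,\theta)\in\mathcal I\times\mathcal J$ on $\overline\Omega\times[0,T)$ and, for every $T'<T$,
$$\rho\in C([0,T'];W^{1,6}),\qquad U\in W^{2,1}_6:=L^6(0,T';W^{2,6})\cap W^{1,6}(0,T';L^6).$$
Recall that $W^{2,1}_6\subset C([0,T'];W^{5/3,6})\subset C([0,T'];C^1(\overline\Omega))$. A strong solution exists for a short time for all data $\rho_0\in W^{1,6}$, $U_0\in W^{5/3,6}$ that satisfy the boundary conditions and take values in the state space (Section 6, Step 5).

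### Known results

Nash [N] proposed in 1958 to prove that such flows stay smooth unless a gross singularity appears, such as an infinite temperature or density.

For **constant** transport coefficients the problem is well understood.

- Sun, Wang and Zhang [SWZ] proved continuation for the ideal gas under bounds on $\rho$, $1/\rho$ and $\theta$, with a restriction on the ratio of the viscosities.
- Wen and Zhu [WZ] removed the bound on $1/\rho$, and Feireisl, Wen and Zhu [FWZ] removed the restriction on the viscosities.
- Huang and Li [HL] proved continuation under a bound on $\rho$ and Serrin's condition on $u$.
- Criteria for more general equations of state or boundary conditions assume bounds on $\rho$, $\theta$ and $u$ [BFM, ABC], or involve $\nabla u$ [CKS].

The transport coefficients of a real gas depend on the temperature. For hard spheres, kinetic theory gives $\mu,\kappa\sim\sqrt\theta$ and $\eta=0$. For such laws much less is known.

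- Feireisl, Novotný and Sun [FNS] proved regularity under the assumption $\nabla u\in L^\infty_{t,x}$, for $\eta=0$ and a specific class of constitutive laws. Their criterion for liquids [FNS2] requires $\mu$ and $\eta$ to be proportional.
- For another class of constitutive laws, Feireisl and Sun [FS] assume that $u$ and $\theta$ are bounded and that $\operatorname{div}u\in L^1_tL^\infty_x$.

To our knowledge, no criterion involving only $\rho$ and $\theta$ was known for temperature-dependent viscosities.

### New results

**Theorem 1.** *Assume (H), and let $(\rho,u,\theta)$ be a strong solution on $[0,T)$ with $T<\infty$. If $(\rho,\theta)$ takes its values in a compact set $K\subset\mathcal I\times\mathcal J$, then the solution extends as a strong solution beyond $T$.*

Thus, when $\mathcal I=\mathcal J=(0,\infty)$, breakdown at a finite time $T$ forces
$$\sup_{\Omega\times[0,T)}\big(\rho+\rho^{-1}+\theta+\theta^{-1}\big)=\infty. \tag{1.2}$$
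The main step is an a priori estimate that uses no regularity of the density.

**Theorem 2.** *Under the hypotheses of Theorem 1,*
$$\|U\|_{C^{\alpha,\alpha/2}(\overline\Omega\times[T/2,T))}\le C.$$
*Here $\alpha\in(0,1/2)$ and $C$ depend only on $\Omega$, $T$, $K$, the constitutive functions and a bound for $\|u_0\|_{L^2}$.*

In the setting of [FNS], a bound on $\nabla u$ implies our hypothesis (see §3.1 there). So, for smooth constitutive laws, Theorem 1 contains their continuation criterion. Section 7 gives consequences for ideal gases and for weak solutions.

Unlike the constant-coefficient results [WZ, FWZ], Theorem 1 leaves the formation of vacuum as a possible cause of breakdown. We also do not treat transport coefficients that depend on the density.

### Method

When $\mu=\mu(\theta)$, the pair $U$ solves a quasilinear parabolic system with a quadratic gradient term. The coefficient of its time derivative has no known modulus of continuity. The elliptic estimates used for constant viscosities are unavailable until $\theta$ is known to be uniformly continuous.

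Huang and Li [HL] replace the temperature equation by the conservation law for the total energy, in which the quadratic heating term cancels. They use this law globally. We use it at each small scale, in a moving frame, and combine it with an entropy identity as in the relative energy method [FN]. This gives a local energy inequality that needs no smallness. From it we deduce that the scaled Dirichlet energy decays whenever it is large or the temperature is nearly constant.

A Harnack inequality then shows that the temperature is nearly constant at some controlled scale. This use of a bounded supersolution goes back to work on systems with quadratic growth [C, GS].

The final step follows the scheme of [HL]. It uses the velocity splitting of [SWZ], Hoff's material derivative estimate [H], and a logarithmic Gronwall inequality.

## 2. Preliminaries

We write $\|\cdot\|_q$ for the spatial $L^q$ norm. On the torus, all statements about the boundary are to be ignored.

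### 2.1. Linear tools

**(A) Korn's inequality.** Since $2\operatorname{div}D^\circ v=\Delta v+\frac13\nabla\operatorname{div}v$, we have $\|\nabla v\|_2^2\le2\|D^\circ v\|_2^2$ for $v$ periodic or in $H^1_0$. The same identity shows that, on $\mathbb R^3$, $\nabla v$ is obtained from $D^\circ v$ by a smooth Fourier multiplier homogeneous of degree zero. By [CF],
$$\int\omega|\nabla v|^2\le C\int\omega|D^\circ v|^2$$
for compactly supported $v\in H^1$ and every Muckenhoupt $A_2$ weight $\omega$. The constant depends only on the $A_2$ constant of $\omega$.

**(B) Weak Harnack inequality** [KS; L, Ch. VII]. Let $0\le h\in W^{2,1}_6$ satisfy $h_t-A:\nabla^2h-B\cdot\nabla h\ge0$ in $B_{1/2}\times(-1,0)$, with $A,B$ bounded and measurable and $A$ uniformly elliptic. Suppose $h\ge1$ on a subset of $B_{1/4}\times(-\frac12,-2\tau)$ of measure at least $\tau$. Then $h\ge c$ on $B_{1/4}\times(-\tau,0)$, where $c>0$ depends only on $\tau$ and the bounds on the coefficients.

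**(C) Elliptic estimates** [ADN, GM]. Let $\theta\in C^1(\overline\Omega)$ and $Lv=\operatorname{div}S(\theta,\nabla v)$, with Dirichlet conditions. This operator is strongly elliptic, and it is coercive by (A). Let $Lv=\nabla\pi$, with $v$ of mean zero on the torus. For $2\le q<\infty$, and for small balls $B=B_R(x)$ with $x\in\overline\Omega$,
$$\|v\|_{W^{1,q}}\le C\|\pi\|_q, \tag{2.1}$$
$$|\nabla v(x)|\le C\big(R^{-3/2}\|\nabla v\|_2+\|\pi\|_{L^\infty(B\cap\Omega)}+R^\alpha[\pi]_{C^\alpha(B\cap\Omega)}\big). \tag{2.2}$$
For $w\in W^{2,q}$ vanishing on $\partial\Omega$,
$$\|w\|_{W^{2,q}}\le C\big(\|Lw\|_q+\||\nabla\theta||\nabla w|\|_q+\|w\|_q\big). \tag{2.3}$$
The constants depend on $\theta$ only through its range and its $C^\alpha$ norm.

**(D) Maximal regularity** [DHP]. Consider the parabolic Lamé system with Dirichlet conditions, or the heat equation with Neumann conditions, in nondivergence form with uniformly continuous, uniformly parabolic coefficients. For a right side in $L^6$ and compatible data in $W^{5/3,6}$, there is a unique solution in $W^{2,1}_6$, with the corresponding estimate.

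### 2.2. Energy identities

Replacing $\theta$ by a primitive of $\kappa(\theta)$ preserves (H). So we assume $\kappa\equiv1$. We also enlarge $K$ to a compact rectangle $K_\rho\times K_\theta$. Until Section 6, constants depend only on the quantities listed in Theorem 2.

Put $a=\rho e_\theta$, $p_*=p-\rho^2e_\rho$ and $\mathcal D=S:\nabla u+|\nabla\theta|^2$. Then $C^{-1}\le a\le C$,
$$a\dot\theta-\Delta\theta=S:\nabla u-p_*\operatorname{div}u, \tag{2.4}$$
and
$$c\big(|D^\circ u|^2+|S|^2+|\nabla\theta|^2\big)\le\mathcal D\le C|\nabla U|^2 .$$

Fix $b\in\mathbb R^3$ and $k\in K_\theta$. The total energy in the frame moving with velocity $b$ is $E=e+\frac12|u-b|^2$. It satisfies
$$\rho\dot E=\operatorname{div}\big(\nabla\theta+(S-p\mathbb I)(u-b)\big). \tag{2.5}$$
Define
$$g=\exp(k-\theta),\qquad \Sigma=\int_k^\theta e_\theta(\rho,z)\exp(k-z)\,dz .$$
Multiplying (2.4) by $g$ and using $\dot\rho=-\rho\operatorname{div}u$ gives the entropy-type identity
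$$\rho\dot\Sigma=\Delta(1-g)+g\mathcal D+O(|\nabla u|). \tag{2.6}$$
The function
$$H=E-e(\rho,k)-\Sigma=\tfrac12|u-b|^2+\int_k^\theta e_\theta(\rho,z)\big(1-\exp(k-z)\big)\,dz$$
is comparable to $|U-(b,k)|^2$. By (2.5) and (2.6),
$$\rho\dot H+g\mathcal D=\operatorname{div}\big((1-g)\nabla\theta+(S-p\mathbb I)(u-b)\big)+O(|\nabla u|). \tag{2.7}$$
All constants here are independent of $b$ and $k$. Note that $C^{-1}\le g\le C$ and $|\Sigma|+|1-g|\le C|\theta-k|$.

Integrate (2.5) with $b=0$. Then test the momentum equation with $u$ and use (A). Finally integrate (2.6). These three steps give
$$\sup_{t<T}\|u(t)\|_2^2+\int_0^T\|\nabla U\|_2^2\,dt\le C. \tag{2.8}$$

### 2.3. Cylinders and scaling

Extend $u$ to $\mathbb R^3$ by zero, or periodically on the torus. Fix a small $r_0=r_0(\Omega,T)\le1$ with $r_0^2\le T/8$. For $x_0\in\overline\Omega$, $t_0\in[T/4,T)$ and $r\le r_0$, let
$$Q_r=(\Omega\cap B_r(x_0))\times(t_0-r^2,t_0).$$
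We call $Q_r$ *admissible* if $B_r(x_0)\subset\Omega$ (the interior case) or $x_0\in\partial\Omega$ (the boundary case). Define
$$\mathcal E(r)=r+r^{-3}\iint_{Q_r}|\nabla U|^2,\qquad
\mathcal F(r)=\min_k\ r^{-5}\iint_{Q_r}|\theta-k|^2 .$$

To *rescale* an admissible cylinder, put $x=x_0+ry$ and $t=t_0+r^2s$, and leave the values of $\rho,u,\theta$ unchanged. The cylinder becomes $Q=G\times(-1,0)$. Either $G=B_1$ or, after a rotation, $G$ is the part of $B_1$ above a graph of $C^2$ norm $O(r)$ tangent to $\{y_3=0\}$ at the origin. The Poincaré, Sobolev and extension constants of these domains are uniform.

Set $\beta=ru$. The rescaled identities are obtained from the original ones by three changes:

- the dot becomes $\partial_s+\beta\cdot\nabla$;
- $p$ becomes $rp$;
- each error $O(|\nabla u|)$ becomes $O(r|\nabla u|)$.

In particular, write
$$\rho\,\big(u-b,\ e(\rho,\theta)-e(\rho,k)\big)=M\,\big(U-(b,k)\big)=:W ,$$
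where $M$ is diagonal with entries between $C^{-1}$ and $C$. In rescaled variables,
$$\partial_sW+\operatorname{div}(W\otimes\beta)=\operatorname{div}(S-rp\mathbb I,\ \nabla\theta)+\big(0,\ S:\nabla u+O(r|\nabla u|)\big). \tag{2.9}$$

## 3. Four lemmas

The first lemma shows that transport is negligible at small scales. It is the reason no hypothesis on the velocity is needed.

**Lemma 1.** *For $r\le r_0^2$,*
$$r^{-1}\iint_{Q_r}|\nabla u|^2+r^{-3}\iint_{Q_r}|u|^2\le Cr^{1/2}.$$
*In rescaled variables this reads $\|\beta\|_{L^2(-1,0;H^1(G))}\le Cr^{1/4}$.*

*Proof.* Let $\Lambda=(t_0-r^2,t_0)$ and $r\le R\le2r_0$. All balls are centred at $x_0$. Let $\zeta(x)$ be a cutoff between $B_R$ and $B_{2R}$. Test (2.6) with $\zeta^2$ over $\Lambda$, and absorb the term containing $\nabla\theta\cdot\nabla\zeta^2$. By (2.8),
$$
\begin{aligned}
\int_\Lambda\!\int\mathcal D\zeta^2&\le CR^3+C\int_\Lambda\!\int\big(|u||\nabla\zeta|+|\nabla\zeta|^2+|\nabla u|\zeta^2\big)\\
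&\le C\big(R^3+r^2R^{1/2}+r^2R+rR^{3/2}\big)\le CR^{5/2}.
\end{aligned}
$$
Let $\omega=(r+|x-x_0|)^{-2}$, which is an $A_2$ weight uniformly in $r$. Summing over dyadic $R$ gives $\int_\Lambda\int_{B_{2r_0}}\omega|D^\circ u|^2\le C$.

Apply (A) to $\chi u$, where $\chi$ is a cutoff between $B_{r_0}$ and $B_{2r_0}$. With (2.8), this gives $\int_\Lambda\int_{B_{r_0}}\omega|\nabla u|^2\le C$. Hence
$$\|\nabla u\|_{L^2(B_R\times\Lambda)}\le CR\qquad(r\le R\le r_0). \tag{3.1}$$
Taking $R=r$ bounds the first term in the lemma by $Cr$.

Let $u_R(t)$ be the mean of $u(t)$ on $B_R$. By Poincaré's inequality and (3.1), $\|u_R-u_{R'}\|_{L^2(\Lambda)}\le CR^{1/2}$ for $R/2\le R'\le R$. By (2.8), $\|u_R\|_{L^2(\Lambda)}\le CrR^{-3/2}$. Telescoping from $R=\sqrt r$ down to $r$ gives $\|u_r\|_{L^2(\Lambda)}\le Cr^{1/4}$. Poincaré's inequality on $B_r$ now bounds the second term. ∎

**Lemma 2.** *There is $r_1\in(0,r_0^2]$ with the following property. For every admissible $Q_r$ with $r\le r_1$ there are $b\in\mathbb R^3$ and $k\in K_\theta$, with $b=0$ in the boundary case, such that*
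$$r^{-5}\iint_{Q_r}|U-(b,k)|^2\le C_1\mathcal E(r).$$
*In particular, $\mathcal F(r)\le C_1\mathcal E(r)$.*

*Proof.* Rescale, and put $\varepsilon=\mathcal E(r)^{1/2}\ge r$. Fix $0\le\phi\in C_c^\infty(G)$ with integral one and uniformly bounded $C^1$ norm. Let $m(s)=\int W\phi\,dy$. By the intermediate value theorem, we can choose $k$ so that $m_4(-1)=0$. In the interior case, choose $b$ so that the other components of $m(-1)$ vanish too.

Let $V=U-(b,k)$. Poincaré's inequality with the weighted mean gives
$$\|V_i(s)\|_2\le C\|\nabla U(s)\|_2+C|m_i(s)|.$$
By (2.9) and Lemma 1, each component with $m_i(-1)=0$ satisfies
$$\sup_s|m_i|\le Cr^{1/4}\|V_i\|_{L^2(Q)}+C\varepsilon+C\varepsilon^2\mathbf 1_{\{i=4\}}.$$
For small $r$ the first term can be absorbed. Since $|V_4|\le C$, we get $\|V_4\|_{L^2(Q)}\le C\min(1,\varepsilon+\varepsilon^2)\le C\varepsilon$. In the interior case the velocity components are also bounded by $C\varepsilon$.

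In the boundary case, $u$ vanishes on a fixed fraction of $B_1$. So $\|u\|_{L^2(Q)}\le C\varepsilon$ by Poincaré's inequality. ∎

For $0<\sigma\le1/8$, define in rescaled variables
$$P=(G\cap B_{1/2})\times(-\tfrac12,-\sigma^2).$$
The oscillation of the temperature controls the dissipation in this cylinder, which stops short of the top time.

**Lemma 3.** *For admissible $Q_r$ with $r\le r_1$, we have in rescaled variables*
$$\iint_P\mathcal D\le C_\sigma\big(\mathcal F(r)^{1/2}+r^{1/4}\big).$$
*In particular, the left side is bounded by a constant depending on $\sigma$.*

*Proof.* Let $k$ be the mean of $\theta$ on $Q$. Take $0\le\psi\in C_c^\infty(B_1\times(-1,0))$, radial in $y$ and equal to one on $P$. On the rescaled boundary $|y\cdot\mathbf n|\le Cr$, so $|\partial_{\mathbf n}\psi|\le Cr$ there.

Test (2.6) with $\psi$, and integrate the Laplacian by parts twice:
$$\iint g\mathcal D\psi\le C\iint|\theta-k|\big(|\psi_s|+|\Delta\psi|\big)+C\iint_Q\big(|\beta|+|\nabla\beta|\big)+Cr .$$
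The Cauchy–Schwarz inequality and Lemma 1 finish the proof. ∎

**Lemma 4.** *Let $G_\infty$ be $B_1$ or the upper half-ball, and let $P_\infty=(G_\infty\cap B_{1/2})\times(-\frac12,-\sigma^2)$. Let $M_0(y)$ be a measurable diagonal matrix with entries in $[C^{-1},C]$. Let*
$$S_0(\nabla v)=2\mu_0D^\circ v+\eta_0(\operatorname{div}v)\mathbb I,$$
*with constants $\mu_0\in[C^{-1},C]$ and $\eta_0\in[0,C]$. Suppose $V=(v,\vartheta)\in L^2_sH^1_y$ is a weak solution of*
$$M_0\,\partial_sV=\operatorname{div}\big(S_0(\nabla v),\nabla\vartheta\big)\quad\text{in }P_\infty, \tag{3.2}$$
*with $v=0$ and $\partial_{\mathbf n}\vartheta=0$ on the flat boundary, and $\|V\|_{L^2(P_\infty)}\le C$. Then $V^*=V(0,-\sigma^2)$ is well defined, $|V^*|\le C'$, and*
$$|V(y,s)-V^*|\le C'\big(|y|^{1/2}+|s+\sigma^2|\big)\qquad\big(|y|\le\tfrac14,\ -\tfrac14\le s\le-\sigma^2\big).$$
*The constant $C'$ is independent of $\sigma$. In the half-ball case, the velocity part of $V^*$ is zero.*

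*Proof.* The coefficients do not depend on $s$. So backward time mollifications of $V$, and all their time derivatives, are solutions. It suffices to estimate these.

Let $\zeta$ be a cutoff vanishing near the bottom and the curved side of the cylinder. Testing with $\zeta^2V$ and using (A) bounds $\nabla V$ in $L^2$ of a smaller cylinder by $\|V\|_{L^2}$. The spatial bilinear form is symmetric and pointwise nonnegative. Hence testing with $\zeta^2\partial_sV$ bounds $\partial_sV$ in $L^2$ of a smaller cylinder by $\|\nabla V\|_{L^2}$. Both estimates hold up to the top time.

By iteration, $\partial_s^jV$ is bounded in $L^2H^1$ on a smaller cylinder for $j\le3$. It is therefore bounded in $L^\infty H^1$ for $j\le2$. The constant-coefficient elliptic $H^2$ estimate, applied to (3.2) and to its time derivative, bounds $V$ and $\partial_sV$ in $L^\infty H^2\subset L^\infty C^{1/2}$. ∎

## 4. Decay of the scaled energy

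**Proposition 5.** *There are $\sigma\in(0,\frac18]$, $\delta>0$ and $r_2\in(0,r_1]$ with the following property. If $Q_r$ is admissible, $r\le r_2$, and*
$$\mathcal F(r)\le\delta\qquad\text{or}\qquad\mathcal E(r)\ge\delta^{-1},$$
*then $\mathcal E(\sigma r)\le\frac12\mathcal E(r)$.*

*Proof.* Fix $\sigma\le1/8$. Consider a sequence of admissible cylinders with $r_n\to0$, possibly for different solutions with the same bounds. Put $\varepsilon_n^2=\mathcal E(r_n)$, and assume that one of the following holds:
$$\text{(i)}\ \ \mathcal F(r_n)\to0,\qquad\qquad\text{(ii)}\ \ \varepsilon_n\to\infty .$$
We show that, along a subsequence,
$$\limsup_n\ \mathcal E(\sigma r_n)/\varepsilon_n^2\le C_*\sigma, \tag{4.1}$$
with $C_*$ independent of $\sigma$ and of the sequence. Choosing $\sigma$ with $C_*\sigma<1/2$ then proves the proposition by contradiction.

Rescale. Take $b_n$ from Lemma 2, let $k_n$ be the mean of $\theta_n$, and put
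$$V_n=(v_n,\vartheta_n)=\varepsilon_n^{-1}\big(U_n-(b_n,k_n)\big).$$
By Lemma 2, $V_n$ is bounded in $L^2(-1,0;H^1(G_n))$. Also $r_n/\varepsilon_n\le r_n^{1/2}$.

We may assume that $k_n\to k$, and that either $G_n=G_\infty=B_1$ or $G_n$ tends to the half-ball $G_\infty$. In the latter case, extend $v_n$ by zero and $\vartheta_n$ by uniformly bounded extension operators. Then we may assume $V_n\rightharpoonup V=(v,\vartheta)$ in $L^2H^1(B_1)$, with $v=0$ on the flat boundary.

In case (i), $\theta_n-k_n\to0$ in $L^2$. In case (ii), $\vartheta_n\to0$ uniformly on $G_n\times(-1,0)$, because $\theta_n$ is bounded.

**Step 1: the limit below the top layer.** We first note that
$$\varepsilon_n^{-1}\iint_{P_n}\mathcal D_n\to0 .$$
In case (ii) this follows from Lemma 3. In case (i), the integral tends to zero by Lemma 3 and is at most $C\varepsilon_n^2$, which also suffices. Dividing (2.9) by $\varepsilon_n$ and using Lemma 1, we obtain
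$$\partial_s(M_nV_n)=\operatorname{div}\big(S(\theta_n,\nabla v_n),\nabla\vartheta_n\big)+\operatorname{div}A_n+A_n', \tag{4.2}$$
where $A_n,A_n'\to0$ in $L^1(P_n)$. The flux in the last component has zero normal trace on the physical boundary.

Let $\widetilde M_n=\rho_n\operatorname{diag}(1,1,1,e_\theta(\rho_n,k_n))$. By the continuity equation, each entry satisfies
$$\partial_s\widetilde M_n+\operatorname{div}(\widetilde M_n\beta_n)=O(|\nabla\beta_n|).$$
By Lemma 1, a subsequence of $\widetilde M_n$ converges weakly-$*$ to a matrix $M_0(y)$ independent of $s$. Moreover, $\int\widetilde M_n\phi\,dy$ converges uniformly in $s$ for each $\phi\in C_c^\infty(G_\infty)$.

The matrices $M_n$ and $\widetilde M_n$ differ only in the last entry, and by at most $C|\theta_n-k_n|$. So in both cases
$$(M_n-\widetilde M_n)V_n\to0\quad\text{in }L^1. \tag{4.3}$$

Let $\Lambda=(-\frac12,-\sigma^2)$. We claim that
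$$\mathbf 1_{G_n}V_n\to\mathbf 1_{G_\infty}V\quad\text{strongly in }L^2(B_{1/2}\times\Lambda). \tag{4.4}$$
For the last component in case (ii), this is already known. In every other situation, fix the component $i$ and a nonzero $0\le\phi\in C_c^\infty(G_\infty\cap B_{1/2})$. Consider the weighted mean
$$\frac{\int M_n^{ii}V_n^i\phi\,dy}{\int M_n^{ii}\phi\,dy}.$$
Its numerator is bounded in $W^{1,1}(\Lambda)$, by (4.2). Its denominator is bounded below and converges in measure. So these means are precompact in $L^2(\Lambda)$.

Now take disjoint cubes of side $h$, compactly contained in $G_\infty\cap B_{1/2}$ and covering it up to measure $O(h)$. Use one rescaled bump function $\phi$ in each cube. By Poincaré's inequality, $V_n^i$ differs from its weighted means on these cubes by $O(h)$ in $L^2$. For large $n$, the remaining set contributes $O(h^{1/3})$, because $V_n$ is bounded in $L^2L^6$. This proves (4.4).

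It remains to identify the stress. In case (i), $S(\theta_n,\nabla v_n)\rightharpoonup S(k,\nabla v)$. In case (ii), Lemma 3 shows that $S(\theta_n,\nabla v_n)$ and $D^\circ v_n$ both tend to zero in $L^2(P_n)$. The limiting stress is then $0=2\mu(k)D^\circ v$.

By (4.2)–(4.4), in either case $V$ solves a system of the form (3.2), with its boundary conditions. Let $V^*$ be given by Lemma 4.

**Step 2: the total energy carries the estimate to the top.** Let $(b_n^*,k_n^*)$ be the point $(b_n,k_n)+\varepsilon_nV^*$ with its last component projected onto $K_\theta$. In the boundary case $b_n^*=0$. Put
$$Z_n=\varepsilon_n^{-1}\big(U_n-(b_n^*,k_n^*)\big).$$
Then $\nabla Z_n=\nabla V_n$ and $|Z_n|\le|V_n-V^*|$. In particular $\|Z_n\|_{L^2H^1}\le C$.

Define
$$\lambda=\exp\big(-1/(4\sigma)\big),\qquad\zeta(y)=\big(\exp(-|y|/\sigma)-\lambda\big)_+ .$$
This function vanishes outside $B_{1/4}$ and is at least $1/5$ on $B_\sigma$. It satisfies $|\nabla\zeta|\le\sigma^{-1}(\zeta+\lambda)$.

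Use (2.7) with $(b,k)=(b_n^*,k_n^*)$, and test it with $\varepsilon_n^{-2}\zeta^2$. There are no boundary terms. We drop the index $n$, and put $Y=\varepsilon^{-2}\int\rho H\zeta^2$, which is comparable to $\|\zeta Z\|_2^2$. Then
$$
\begin{aligned}
Y'+c\,\varepsilon^{-2}\!\int\mathcal D\zeta^2\le{}& C\int|Z|\big(|\nabla Z|+r^{1/2}\big)\zeta|\nabla\zeta|\\
&+Cr^{1/2}\int|\nabla Z|\zeta^2+C\int|\beta||Z|^2\zeta|\nabla\zeta| .
\end{aligned}
$$
Applying (A) to the velocity part of $\zeta Z$ gives
$$\int\zeta^2|\nabla Z|^2\le C\varepsilon^{-2}\int\mathcal D\zeta^2+C\int|Z|^2|\nabla\zeta|^2 .$$
The term containing $\beta$ is at most $h_nY^{1/2}\le h_n(1+Y)$, where $h_n(s)=C\sigma^{-1}\|\beta\|_3\|Z\|_6$. By Lemma 1, $h_n\to0$ in $L^1(-1,0)$. Young's inequality now yields
$$Y'+c\int\zeta^2|\nabla Z|^2\le(C\sigma^{-2}+h_n)Y+C\sigma^{-2}\lambda^2\|Z\|_2^2+h_n+Cr_n .$$

Apply Gronwall's inequality on $(s,0)$, and average over $s\in(-2\sigma^2,-\sigma^2)$. These intervals have length at most $2\sigma^2$, so for large $n$ the Gronwall factor is bounded independently of $\sigma$. By (4.4) and Lemma 4,
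$$
\begin{aligned}
\limsup_n\int_{-\sigma^2}^0\int_{G_n\cap B_\sigma}|\nabla V_n|^2
&\le C\sigma^{-2}\int_{-2\sigma^2}^{-\sigma^2}\int_{G_\infty}\zeta^2|V-V^*|^2+C\sigma^{-2}\lambda^2\\
&\le C\int_{\mathbb R^3}\exp(-2|y|/\sigma)\big(|y|+\sigma^4\big)\,dy+C\sigma^{-2}\lambda^2\\
&\le C\sigma^4 .
\end{aligned}
$$
Multiplying by $\sigma^{-3}$ and using $\sigma r_n\le\sigma\varepsilon_n^2$ gives (4.1). ∎

## 5. Proof of Theorem 2

We will twice use the following observation. Suppose $d=\operatorname{dist}(x_0,\partial\Omega)>0$ is small, and let $x_1$ be a nearest boundary point. Since $B_d(x_0)\subset B_{2d}(x_1)$,
$$\mathcal E(x_0;d)\le8\,\mathcal E(x_1;2d). \tag{5.1}$$

**Lemma 6.** *There is a constant $A$ such that $\mathcal E(r)\le A$ for all admissible $Q_r$ with $r\le r_2$. Moreover, $\|u\|_{L^6(\Omega\times(T/4,T))}\le C$.*

*Proof.* We always have $\mathcal E(\sigma r)\le\sigma^{-3}\mathcal E(r)$. So Proposition 5 gives
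$$\mathcal E(\sigma r)\le\max\big\{\tfrac12\mathcal E(r),\ \sigma^{-3}\delta^{-1}\big\}.$$
Hence $\mathcal E(r)\le C(1+\mathcal E(R))$ whenever $r\le R\le r_2$ and $Q_R$ is admissible.

Radii at least $r_2/2$ are controlled by (2.8). If $d=0$ or $d\ge r_2/2$, start from $R=r_2/2$. Otherwise start from $R=d$, and use (5.1) and the boundary case. This proves the first claim.

A ball that meets $\partial\Omega$ lies in a ball of twice the radius centred on $\partial\Omega$. So Lemma 2 shows that the extended $u$ has uniformly bounded mean oscillation on all small parabolic cylinders in $\mathbb R^3\times(T/4,T)$. The John–Nirenberg inequality and (2.8) give the $L^6$ bound. ∎

From now on $t_0\ge T/2$.

**Lemma 7.** *For each $\tau>0$ there are $R_\tau\in(0,r_2]$ and $c_\tau>0$ with the following property. If $Q_R$ is admissible and $R\le R_\tau$, then $\mathcal F(r)\le\tau$ for some $r\in[c_\tau R,R]$.*

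*Proof.* Let $h_0=-\exp(-\theta)$. By (2.4) and Young's inequality,
$$a\,\partial_th_0-\Delta h_0=\exp(-\theta)\big(\mathcal D-p_*\operatorname{div}u-a\,u\cdot\nabla\theta\big)\ge-f,$$
where $f=C(|\nabla u|+|u|^2)$. By Lemma 6 and Hölder's inequality, $\iint_{Q_R}f^2\le CR^{5/3}$.

Let $w$ solve
$$aw_t-\Delta w=f\mathbf 1_{Q_R}\quad\text{in }\Omega\times(t_0-R^2,t_0),$$
with zero initial and Neumann data. Since $t_0<T$, the coefficient $a$ is continuous and $f$ is bounded on the closure of this cylinder. So $w\in W^{2,1}_6$ exists by (D), and $w\ge0$ by the maximum principle.

Testing with $w_t$ gives $\|w_t\|_{L^2}\le C\|f\|_{L^2(Q_R)}$. This uses only the lower bound on $a$. Therefore
$$R^{-5}\iint_{Q_R}w^2\le CR^{2/3}. \tag{5.2}$$
The function $h=h_0+w$ is a supersolution of $a\partial_t-\Delta$ in $Q_R$. It satisfies the Neumann condition, and $h\ge-C_0$.

We use the following consequence of (B).

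> For each $\xi\in(0,1)$ there is $\nu=\nu(\xi)\in(0,\frac18)$ with this property. If $\tilde h\ge0$ is a Neumann supersolution in an admissible $Q_\ell$, and $|\{\tilde h\ge\xi\}\cap Q_{\ell/8}|\ge\xi\ell^5$, then $\tilde h\ge\nu$ in $Q_{\nu\ell}$.

Indeed, at least half of that set lies below the time $t_0-c\xi\ell^2$, so (B) applies in the interior case. In the boundary case, use boundary normal coordinates. In them the Laplacian has no mixed normal–tangential second derivatives. By the Neumann condition, the even reflection of $\tilde h$ is a $W^{2,1}_6$ supersolution of an operator as in (B).

Fix $\xi$, and then fix an integer $N>(C_0+1)/\nu$. Put $R_j=\nu^jR$ and $m_j=\inf_{Q_{R_j}}h$. By (5.2), if $R$ is small enough in terms of $\xi$, the mean of $w^2$ on $Q_{R_j/8}$ is at most $\xi$ for every $j\le N$. Since $h\le w$, it follows that
$$-C_0\le m_0\le\dots\le m_N\le1 .$$
So $m_{j+1}-m_j<\nu$ for some $j<N$. Applying the statement above to $h-m_j$ gives
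$$|\{h-m_j\ge\xi\}\cap Q_{R_j/8}|<\xi R_j^5 .$$
On this set $|h_0-m_j|\le C$. On the rest of $Q_{R_j/8}$ we have $|h_0-m_j|\le\xi+w$. So the mean of $|h_0-m_j|^2$ on $Q_{R_j/8}$ is at most $C\xi$.

Since $\theta$ is a Lipschitz function of $h_0$, we obtain $\mathcal F(R_j/8)\le C\xi$, with $C$ independent of $\xi$. Choose $\xi$ so that $C\xi\le\tau$. ∎

**Proof of Theorem 2.** Choose $j_0$ with $2^{-j_0}C_1A\le\delta$, and put $\tau=\sigma^{5j_0}\delta$. Let $Q_R$ be admissible with $R\le R_\tau$, and let $r_*$ be the radius given by Lemma 7.

For $j\le j_0$ we have $\mathcal F(\sigma^jr_*)\le\sigma^{-5j}\tau\le\delta$. So Proposition 5 applies at these scales, and it gives $\mathcal E(\sigma^{j_0}r_*)\le\delta/C_1$. From then on, the inequality $\mathcal F\le C_1\mathcal E$ shows by induction that Proposition 5 applies at every later scale. Thus $\mathcal E(\sigma^jr_*)\le2^{-j}\mathcal E(r_*)$ for all $j$.

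Define $\alpha$ by $\sigma^{2\alpha}=1/2$. Since $r_*\ge c_\tau R$,
$$\mathcal E(r)\le C(r/R)^{2\alpha}\mathcal E(R)\qquad(0<r\le R).$$
If $d=0$ or $d\ge R_\tau/2$, take $R=R_\tau/2$. Otherwise take $R=d$, and use (5.1) and the boundary case. We obtain $\mathcal E(r)\le Cr^{2\alpha}$ for all small admissible cylinders.

Every other small cylinder lies in a boundary cylinder of twice the radius. So Lemma 2 gives
$$\min_{\bar U\in\mathbb R^4}\ r^{-5}\iint_{Q_r}|U-\bar U|^2\le Cr^{2\alpha}$$
for all $x_0\in\overline\Omega$, all $t_0\in[T/2,T)$ and all small $r$. Campanato's characterization of Hölder spaces, together with (2.8), proves the theorem. ∎

## 6. Proof of Theorem 1

We work on $[T/2,T)$. Constants may now also depend on the solution on $[0,3T/4]$.

We use the following interpolation inequality. For $f$ in a bounded set of $C^\alpha(\overline\Omega)$ and any $\tau>0$,
$$\|\nabla f\|_{2q}^2\le\tau\|f\|_{W^{2,q}}+C_\tau . \tag{6.1}$$
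To prove it, split $f$ into a mollification and a remainder $f_1$ that is small in $L^\infty$. Then apply the Gagliardo–Nirenberg inequality $\|\nabla f_1\|_{2q}^2\le C\|f_1\|_\infty\|f_1\|_{W^{2,q}}$.

**Step 1: splitting the velocity.** At almost every time, write $u=v+w$, where $Lv=\nabla p$ and $Lw=\rho\dot u$. By Theorem 2, the constants in (C) are uniform in time. By (2.1), $\|v\|_{W^{1,12}}\le C$. So $w$, like $\theta$, is bounded in $C^\alpha$.

For $q\in\{3,6\}$, estimate (2.3) and the elliptic Neumann estimate for (2.4) give
$$\|w\|_{W^{2,q}}+\|\theta\|_{W^{2,q}}\le C\big(1+\|\dot U\|_q+\|\nabla w\|_{2q}^2+\|\nabla\theta\|_{2q}^2\big).$$
By (6.1), the quadratic terms can be absorbed. Using (6.1) once more, we obtain for every $\tau>0$
$$\|w\|_{W^{2,q}}+\|\theta\|_{W^{2,q}}\le C(1+\|\dot U\|_q),\qquad
\|\nabla U\|_{2q}^2\le\tau\|\dot U\|_q+C_\tau . \tag{6.2}$$

**Step 2: the material derivative.** Put
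$$\mathsf M=\operatorname{diag}(\rho,\rho,\rho,a),\qquad\mathsf F=(S-p\mathbb I,\nabla\theta),\qquad f=(0,\ S:\nabla u-p_*\operatorname{div}u).$$
For every $\phi$ whose velocity part vanishes on $\partial\Omega$,
$$\int\big(\mathsf M\dot U\cdot\phi+\mathsf F:\nabla\phi-f\cdot\phi\big)=0. \tag{6.3}$$
Let $\Gamma=1+|\nabla U|$. Since $(\nabla U)^{\displaystyle\cdot}=\nabla\dot U-\nabla U\,\nabla u$, we have
$$|\dot{\mathsf M}|\le C(\Gamma+|\dot U|),\qquad
|\dot f|\le C\big(\Gamma|\nabla\dot U|+\Gamma^2|\dot U|+\Gamma^3\big),$$
$$\dot{\mathsf F}=\big(S(\theta,\nabla\dot u),\nabla\dot\theta\big)+O\big(\Gamma|\dot U|+\Gamma^2\big).$$
Put $X=\|\dot U\|_3$ and $Y=\|\nabla\dot U\|_2$. Differentiate (6.3) along the flow and test the result with $\dot U$. By (A), Young's inequality and (6.2) with $q=3$,
$$\frac{d}{dt}\int\mathsf M\dot U\cdot\dot U+cY^2\le C\int\big(|\dot U|^3+\Gamma^6\big)\le C(1+X^3). \tag{6.4}$$

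We justify this computation for strong solutions. On a compact subinterval of $(0,T)$, the flow of $u$ consists of $C^1$ diffeomorphisms of $\overline\Omega$ whose gradients are Lipschitz in time. In Lagrangian coordinates, $\dot U$ becomes $\partial_t\hat U\in L^6$, and $\nabla\hat U$ is bounded. The coefficients of (6.3) are bounded and have time derivatives in $L^6$.

Take a time difference quotient of (6.3) in these coordinates. Test it with the difference quotient of $\hat U$, multiplied by a cutoff in time. By coercivity, these quotients are bounded in $L^2_{\rm loc}H^1$. They are time averages of $\partial_t\hat U$, so they converge to it strongly in $L^2_{\rm loc}H^1\cap L^6_{\rm loc}$. We can therefore pass to the limit in their energy identity. This gives (6.4), and shows that $\int\mathsf M\dot U\cdot\dot U$ is locally absolutely continuous on $(0,T)$.

To control $X^3$, take $\phi=|\dot U|\dot U$ in (6.3). For any $\tau>0$,
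$$X^3\le C\|\Gamma\|_6XY+C\|\Gamma\|_6^2X^2\le\tau Y^2+C_\tau\|\Gamma\|_6^2X^2 .$$
By (6.2), $\|\Gamma\|_6^2\le\tau'X+C_{\tau'}$ for any $\tau'>0$. Taking $\tau'$ small in terms of $\tau$ gives $X^3\le2\tau Y^2+C'_\tau$. Insert this in (6.4) with $\tau$ small, and integrate:
$$\sup_{T/2\le t<T}\|\dot U\|_2^2+\int_{T/2}^T\|\nabla\dot U\|_2^2\,dt\le C .$$
In particular, $\gamma(t):=1+\|\dot U(t)\|_6$ belongs to $L^2(T/2,T)$.

**Step 3: the density gradient.** Let $z=2+\|\nabla\rho\|_6$, so that $[p]_{C^\alpha}\le Cz$. We claim that
$$\|\nabla v\|_\infty\le C\log z . \tag{6.5}$$
Fix $x\in\overline\Omega$, and put $R_j=2^{-j}r_0$. Split $p=\sum_{j=0}^Np_j$ by restricting it to the following parts of $\Omega$:

- the exterior of $B_{R_1}(x)$, for $j=0$;
- the shell $B_{R_j}(x)\setminus B_{R_{j+1}}(x)$, for $1\le j<N$;
- the ball $B_{R_N}(x)$, for $j=N$.

Let $Lv_j=\nabla p_j$. By (2.1), $\|\nabla v_j\|_2\le CR_j^{3/2}$. For $j<N$, $p_j$ vanishes on $B_{R_{j+1}}(x)$, so (2.2) gives $|\nabla v_j(x)|\le C$. For $j=N$ it gives $|\nabla v_N(x)|\le C(1+2^{-N\alpha}z)$. Choosing $N$ of order $\log z$ proves (6.5).

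By (6.2), $\|\nabla w\|_\infty\le C\gamma$. By (2.3) applied to $u$, together with (6.2), $\|\nabla^2u\|_6\le C(\gamma+z)$. The standard $W^{1,6}$ estimate for the continuity equation now gives
$$z'\le C\|\nabla u\|_\infty z+C\|\nabla^2u\|_6\le C\gamma\,z\log z .$$
Hence $\rho\in L^\infty(T/2,T;W^{1,6})$. The continuity equation then gives $\rho_t\in L^2(T/2,T;L^6)$. By interpolation, $\rho$ is uniformly continuous on $\overline\Omega\times[T/2,T)$.

**Step 4: regularity up to time $T$.** Write the equations for $U$ as
$$U_t-\mathcal A(\rho,\theta)\nabla^2U=F(\rho,U,\nabla\rho,\nabla U), \tag{6.6}$$
where
$$\mathcal A\nabla^2U=\Big(\rho^{-1}\big(\mu\Delta u+(\tfrac\mu3+\eta)\nabla\operatorname{div}u\big),\ a^{-1}\Delta\theta\Big).$$
The function $F$ is affine in $\nabla\rho$. For bounded $u$, it satisfies $|F|\le C(1+|\nabla\rho|+|\nabla U|^2)$.

The coefficients $\mathcal A$ are uniformly continuous up to time $T$. So (D), Step 3 and (6.1) give, on $(T/2,T')$ and uniformly in $T'<T$,
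$$\|U\|_{W^{2,1}_6}\le C+C\||\nabla U|^2\|_{L^6_{t,x}}\le C+\tfrac12\|U\|_{W^{2,1}_6}.$$
Thus $U\in W^{2,1}_6(\Omega\times(0,T))$. Consequently $U\in C([0,T];W^{5/3,6})$ and $\rho\in C([0,T];W^{1,6})$. The state at time $T$ satisfies the boundary conditions, and $(\rho,\theta)(T)$ takes values in $K$.

**Step 5: restarting.** We recall the classical local existence argument for such data $(\rho_0,U_0)$. Let $\mathcal A_0=\mathcal A(\rho_0,\theta_0)$, and let $U^0$ solve $U_t=\mathcal A_0\nabla^2U$ with data $U_0$. For $t_1\le1$, let $\mathcal B$ be the set of $\tilde U$ that satisfy the initial and boundary conditions and
$$\|\tilde U-U^0\|_{W^{2,1}_6(\Omega\times(0,t_1))}\le1 .$$
This set is convex and compact in $C([0,t_1];C^1(\overline\Omega))$.

For $\tilde U\in\mathcal B$, let $\tilde\rho$ solve the continuity equation with velocity $\tilde u$. Uniformly on $\mathcal B$, $\nabla\tilde U$ is bounded, $\tilde\rho$ is bounded in $L^\infty W^{1,6}$, and $(\tilde\rho,\tilde\theta)-(\rho_0,\theta_0)\to0$ uniformly as $t_1\to0$. Define $U$ by
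$$U_t-\mathcal A_0\nabla^2U=\big(\mathcal A(\tilde\rho,\tilde\theta)-\mathcal A_0\big)\nabla^2\tilde U+F(\tilde\rho,\tilde U,\nabla\tilde\rho,\nabla\tilde U),$$
with the same initial and boundary conditions. The right side tends to zero in $L^6$ as $t_1\to0$. So for small $t_1$, the map $\tilde U\mapsto U$ sends $\mathcal B$ into itself.

The map is continuous, because convergence in $\mathcal B$ implies weak $L^6$ convergence of the right side. Schauder's theorem gives a fixed point, which is a strong solution. Starting from the state at time $T$ proves Theorem 1. ∎

## 7. Consequences

In this section $\theta$ is again the original temperature.

**Corollary 8 (ideal gases).** *Let $p=\rho\theta$ and $e=c_v\theta$ with $c_v>0$. Let $\mu,\kappa>0$ and $\eta\ge0$ be smooth on $(0,\infty)$. Suppose a strong solution cannot be continued beyond $T<\infty$. Then (1.2) holds, and*
$$\int_0^T\|\operatorname{div}u\|_\infty\,dt+\sup_{\Omega\times[0,T)}\theta=\infty .$$
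*The term $\theta^{-1}$ can be omitted from (1.2) in each of these cases:*

*(a) $\mu,\eta,\kappa$ extend, subject to (H), to an open interval containing $[0,\infty)$;*

*(b) $\eta(\theta)/\theta$ has a positive lower bound on each bounded subset of $(0,\infty)$.*

*Proof.* Statement (1.2) is Theorem 1. If $\operatorname{div}u\in L^1L^\infty$, the continuity equation bounds $\rho$ and $\rho^{-1}$. The minimum principle also gives
$$\theta\ge\min\theta_0\,\exp\Big(-c_v^{-1}\int_0^t\|\operatorname{div}u\|_\infty\Big). \tag{7.1}$$
So (1.2) forces $\theta$ to be unbounded.

Now suppose that $\rho$, $\rho^{-1}$ and $\theta$ are bounded. In case (a), apply Theorem 1 with the larger temperature interval. The extended solution has positive temperature by (7.1), a contradiction. In case (b),
$$S:\nabla u-\rho\theta\operatorname{div}u\ge-\frac{\rho^2\theta^2}{4\eta}\ge-C\rho\theta .$$
The minimum principle then bounds $\theta^{-1}$, which contradicts (1.2). ∎

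**Corollary 9 (weak solutions).** *In the setting of [FNS, Theorem 2.1], with smooth domain and constitutive functions, the hypothesis $\nabla u\in L^\infty$ can be replaced by $\rho,\rho^{-1},\theta,\theta^{-1}\in L^\infty$. That is, a dissipative weak solution on $(0,T)$ with compatible $W^{3,2}$ data and these bounds is classical.*

*Proof.* It is shown in [FNS] that the weak solution coincides with the local $W^{3,2}$ solution while the latter exists. It is also shown there that the local solution persists, and is classical, as long as $\nabla u$ stays bounded. The local solution is a strong solution in our sense. So Theorem 1 supplies the bound on $\nabla u$ up to the smaller of $T$ and its lifespan. ∎
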